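\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\VaR}{VaR}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbE}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}

\title{Dynamic Programming over Risk Levels for Counting Knapsack Solutions in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting the solutions of a knapsack constraint (\#Knapsack) is a basic \#P-hard problem, yet the time needed to approximate the count has remained unsettled. For $n$ items and relative error $\epsilon$, the best bounds we know of are $\tO(n^{5/2}\epsilon^{-3/2})$ for deterministic algorithms and $\tO(n^{3/2}\epsilon^{-2})$ for randomized ones. This paper gives a deterministic algorithm that runs in time $\tO(n\epsilon^{-2})$, which is optimal in $n$ up to logarithmic factors. The algorithm resembles a nested Value-at-Risk recursion over risk levels. It rests on a compression theorem under which the rounding errors of many summands do not add up. The same bound holds for knapsacks with integer multiplicities, and the method extends to tail probabilities and quantiles of sums of independent discrete random variables.
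\end{abstract}

\section{Introduction}

Given positive integer weights $w_1,\dots,w_n$ and a capacity $T$, the \#Knapsack problem asks for the number of subsets of total weight at most $T$. Up to the factor $2^n$, this is the probability that a weighted sum of fair coins does not exceed a threshold. Probabilities of this kind occur in risk measurement, exact statistical tests and chance-constrained optimization. They may be exponentially small, so one seeks a relative approximation.

The study of such approximations began with the subexponential algorithm of Dyer et al.\ \cite{DFK}. Morris and Sinclair \cite{MS} obtained a polynomial randomized algorithm by Markov chain sampling, and Dyer \cite{Dyer} reduced the time to $\tO(n^{5/2}+n^2\epsilon^{-2})$. The first deterministic polynomial schemes appeared in \cite{GKM,SVV}, with running time $\tO(n^3\epsilon^{-1})$ in \cite{SVV}. Gawrychowski, Markin and Weimann \cite{GMW} improved this to $\tO(n^{5/2}\epsilon^{-3/2})$. More recently, Feng and Jin \cite{FJ} broke the quadratic barrier with a randomized algorithm that takes time $\tO(n^{3/2}\epsilon^{-2})$.

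A related idea is the dynamic programming principle for Value-at-Risk (VaR), which Chen, Delage and Wang \cite{CDW} established on Borel spaces, following \cite{LZB,Hau23,Hau25}. It uses the risk level as the state, rather than the threshold. In its nested form, a continuation is replaced by its quantile function evaluated at an independent uniform variable. This suits \#Knapsack, where thresholds have unbounded resolution but risk levels can be discretized. Indeed, the recursion of \cite{SVV} is the special case of a summand with two equally likely values.

However, known discretizations of this recursion are expensive for two reasons. The risk levels range over $[2^{-n},1]$, and the grid must be very fine because every summand contributes a rounding error. To our knowledge, it has been open whether \#Knapsack has a near-linear time approximation scheme, and even whether it has a deterministic subquadratic one. We answer both questions affirmatively.

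\subsection{Our Contributions}
The paper contains three groups of results.
\begin{itemize}
\item We prove a compression theorem for families of summands (Theorem~\ref{thm:compress}). At a scale chosen jointly for the family, each summand splits into a light part and a small number of short blocks. The light part is rounded on a grid of risk levels, and each block is replaced by a few atoms with nearly the same moments. The relative error of the sum is then a logarithmic multiple of the grid step, rather than the number of summands times that step.

\item Using this theorem, we give a dynamic program for the lower tail of a sum of independent discrete random variables (Theorem~\ref{thm:main}). It stores $\tO(\sqrt m/\epsilon)$ atoms for a partial sum of $m$ variables.

\item As an application, we approximate \#Knapsack deterministically in time $\tO(n\epsilon^{-2})$, for both 0--1 and integer multiplicities (Corollaries~\ref{cor:01} and~\ref{cor:int}). This improves the bound of \cite{FJ} by a factor $\sqrt n$ and removes the randomness. Up to logarithmic factors, it improves the deterministic bounds of \cite{SVV,GMW} whenever $\epsilon>n^{-2}$. For smaller $\epsilon$, the algorithm of \cite{SVV} remains faster.
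\end{itemize}

Section~\ref{sec:prelim} fixes the model and recalls the VaR recursion. Section~\ref{sec:compress} proves the compression theorem, and Section~\ref{sec:dp} builds the dynamic program. Section~\ref{sec:app} treats the knapsack problems, and Section~\ref{sec:conc} lists remaining questions. Two auxiliary lemmas are proved in the appendix.

\subsection{Related Literature}

The closest algorithms are those of \cite{SVV,GMW}. Indexing a counting table by approximate counts is due to \cite{SVV}. Combining such tables along a binary tree is due to \cite{GMW}, and our Lemma~\ref{lem:round} is their sum approximation written in terms of risk levels. Other refinements of deterministic counting appear in \cite{Halman,RT}, and Li and Shi \cite{LS} treat general sums of independent random variables.

We also use several classical tools. Exponential tilting is a standard way to compute small tail probabilities by convolution; see, for example, \cite{Keich}. Restricting partial solutions to windows of square-root width is familiar from knapsack optimization \cite{BDP}. Moment-preserving reduction of a measure by Carath\'eodory's theorem is known as recombination \cite{LL}. We control its effect by Lindeberg's replacement method, and we control the tilt by the coordinate exchange underlying the Efron--Stein inequality \cite{ES}.

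Finally, splitting each summand into a narrow part and a rare wide part, at a scale set by the concentration of the sum, goes back to work of Kolmogorov and Le Cam on infinitely divisible approximation \cite{LeCam}. Those results bound additive errors. Our splitting is defined by a budget on the growth of the risk level, which is what yields a relative error.

\section{Preliminaries}\label{sec:prelim}

\textbf{Notations:} A \emph{measure} is a nonnegative measure on $\mathbb Z$ with finitely many atoms. We write $\mu(x)$ for the weight of $x$, $|\mu|$ for the total mass, $\#\mu$ for the number of atoms, $\mu|_I$ for the restriction to $I$, and $*$ for convolution. For $y\in\mathbb R$ and $\theta\ge0$, let
\[
F_\mu(y):=\sum_{x\le y}\mu(x),\qquad
L_\mu(\theta):=\sum_x\mu(x)e^{-\theta x},\qquad
D(\mu):=\ln\frac{|\mu|}{\min\{\mu(x):\mu(x)>0\}},
\]
with $D(0):=0$. We call $D(\mu)$ the \emph{depth} of $\mu$. We repeatedly use
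\begin{equation}\label{eq:basic}
F_{\mu*\omega}(y)=\sum_z\omega(z)F_\mu(y-z),\qquad
L_{\mu*\omega}=L_\mu L_\omega,\qquad
F_\mu(y)\le e^{\theta y}L_\mu(\theta).
\end{equation}
Constants in $O(\cdot)$ are absolute.

\subsection{Tail Probabilities of Independent Sums}

An instance consists of independent integer random variables $X_1,\dots,X_n$, an integer $T$, and an accuracy $\epsilon\in(0,1/2]$. Each variable is given as a list of its values and their rational probabilities. Let $s$ be the total number of listed values, let $B$ bound the bit length of each input number, and put
\[
p:=\min_i\mbP[X_i=\min X_i],\qquad G:=\mbP[X_1+\dots+X_n\le T],
\]
where $\min X_i$ is the smallest value of $X_i$. An \emph{$\epsilon$-approximation} of $G$ is a floating-point number in $[e^{-\epsilon}G,e^{\epsilon}G]$.

The notation $\tO$ hides factors polynomial in $\log(sB/(p\epsilon))$. We count arithmetic operations and comparisons on integers of $\tO(B)$ bits. The bit complexity is therefore larger by a factor $\tO(B)$.

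\subsection{VaR and Its Decomposition}

For $0\le\alpha<|\mu|$, define
\[
\VaR_\alpha[\mu]:=\min\{x\in\mathbb Z:F_\mu(x)>\alpha\},
\]
and set $\VaR_\alpha[\mu]:=+\infty$ for $\alpha\ge|\mu|$. The VaR of a random variable is that of its law. For independent $X,Y$ with finite supports, the decomposition theorem and the quantile representation in \cite{CDW} give
\begin{equation}\label{eq:nested}
\VaR_\alpha[X+Y]
=\sup_{\zeta:\,\mbE\zeta(Y)\le\alpha}\ \min_y\big\{y+\VaR_{\zeta(y)}[X]\big\}
=\VaR_\alpha\big[\VaR_U[X]+\VaR_{U'}[Y]\big].
\end{equation}
Here $y$ ranges over the values of $Y$, the function $\zeta$ takes values in $[0,1]$, and $U,U'$ are independent and uniform on $[0,1]$.

The constraint on $\zeta$ is linear. Hence rescaling the risk levels of one summand rescales those of the sum by the same factor. We use a similar comparison, which is immediate from \eqref{eq:basic}:
\begin{equation}\label{eq:compare}
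F_\mu\le c\,F_{\mu'}\quad\Longrightarrow\quad F_{\mu*\omega}\le c\,F_{\mu'*\omega}\quad\text{for every measure }\omega.
\end{equation}
It allows a summand to be stored through its VaR on a geometric grid.

\begin{lemma}\label{lem:round}
Let $\nu$ be a measure and $\rho\in(0,1]$. By moving mass of $\nu$ to the right, one obtains a measure $\tilde\nu$ with $O(1+D(\nu)/\rho)$ atoms such that $F_{\tilde\nu}\le F_\nu\le(1+\rho)F_{\tilde\nu}$.
\end{lemma}
\begin{proof}
Assume $\nu\ne0$, and let $z_0$ be its first atom. If $z_j$ is not the last atom, choose any level
\[
(1+\rho/2)F_\nu(z_j)\le\beta_j\le(1+\rho)F_\nu(z_j).
\]
Let $z_{j+1}:=\VaR_{\beta_j}[\nu]$, or the last atom if this is infinite. Move the mass on $(z_j,z_{j+1}]$ to $z_{j+1}$. For $z_j\le y<z_{j+1}$, we have $F_{\tilde\nu}(y)=F_\nu(z_j)\le F_\nu(y)\le\beta_j$. This proves the inequalities. Every step except possibly the last multiplies $F_\nu(z_j)$ by more than $1+\rho/2$, which bounds the number of atoms.
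\end{proof}

\begin{remark}
Rounding $N$ summands in this way loses a factor $(1+\rho)^N$, which forces $\rho$ to be about $\epsilon/N$. Moreover, a sum of $m$ weighted coins can have depth of order $m$. Section~\ref{sec:compress} removes the factor $N$, and Section~\ref{sec:dp} reduces the depth to $\tO(\sqrt m)$.
\end{remark}

\section{Risk-Level Compression Theorem}\label{sec:compress}

Throughout this section, fix $\lambda>0$, an integer $k\ge16$, and $0<\rho\le1/(16k)$. We abbreviate $L_\mu:=L_\mu(\lambda)$.

\subsection{Flat Parts}

For a power of two $\tau\ge1$, the \emph{$\tau$-blocks} are the intervals $[j\tau,(j+1)\tau)$ with $j\in\mathbb Z$. Let $\mu\ne0$ have first atom $x_0$, and put $\sigma:=2^{-k}\mu(x_0)$.

We construct a measure $\phi\le\mu$ by scanning the blocks from left to right. On reaching a block $I$, let $\alpha_I$ be $\sigma$ plus the mass assigned to $\phi$ so far. If $\mu(I)>0$, choose any number $r_I$ with
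\[
\frac{\rho\alpha_I}{2\mu(I)}\le r_I\le\frac{\rho\alpha_I}{\mu(I)},
\qquad\text{and set}\qquad \phi|_I:=\min\{1,r_I\}\,\mu|_I.
\]
The block is \emph{heavy} if $r_I<1$, and \emph{light} otherwise. We call $\phi$ the \emph{flat part} of $\mu$ at scale $\tau$. Thus no block may raise the risk level $\alpha_I$ by more than a factor $1+\rho$. The freedom in $r_I$ accommodates finite precision.

\begin{lemma}\label{lem:flat}
The flat part has the following properties.
\begin{enumerate}[label=(\roman*)]
\item There are $O((k+D(\mu))/\rho)$ heavy blocks.
\item For every $y\in\mathbb R$ and integer $c\ge1$,
\[
F_\phi(y+c\tau)\le(1+\rho)^{c+1}\big(F_\phi(y)+\sigma\one\{y+c\tau\ge x_0\}\big).
\]
\item If $\lambda\tau\ge2\rho$, then $L_\phi\le2^{1-k}L_\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A heavy block multiplies the level by at least $1+\rho/2$. The level starts at $\sigma$ and never exceeds $\sigma+|\mu|\le2^{k+1}e^{D(\mu)}\sigma$.

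(ii) The left side vanishes if $y+c\tau<x_0$. Otherwise, consider the at most $c+1$ blocks that meet $(y,y+c\tau]$. The level before the first is at most $\sigma+F_\phi(y)$, and the level after the last is at least $F_\phi(y+c\tau)$. Each block multiplies the level by at most $1+\rho$.

(iii) Number the consecutive blocks $I_0,I_1,\dots$ so that $x_0\in I_0$. Then $\phi(I_j)\le\rho\sigma(1+\rho)^j$. For $j\ge1$, the block $I_j$ lies to the right of $x_0+(j-1)\tau$. Since $(1+\rho)e^{-\lambda\tau}\le e^{-\rho}$ and $1-e^{-\rho}\ge\rho/(1+\rho)$,
\[
L_\phi\le\rho\sigma e^{-\lambda x_0}\Big(1+\frac{1+\rho}{1-e^{-\rho}}\Big)
\le\big(\rho+(1+\rho)^2\big)\sigma e^{-\lambda x_0}
\le2\sigma e^{-\lambda x_0}\le2^{1-k}L_\mu.\qedhere
\]
\end{proof}

\subsection{Compression of a Family}

Let $\mu_1,\dots,\mu_N$ be nonzero measures, with $N\le2^k/16$. Write $\phi_u^\tau$ for the flat part of $\mu_u$ at scale $\tau$. Define
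\[
W(\tau):=\sum_{u=1}^N\frac{L_{\phi_u^\tau}}{L_{\mu_u}},
\]
and let $\widehat W(\tau)$ be an estimate of $W(\tau)$ with additive error at most $1$. The \emph{compression} of the family consists of three steps.

\begin{enumerate}[label=(P\arabic*)]
\item \emph{Choose a common scale.} If $\widehat W(1)\le k+1$, take $\tau=1$. Otherwise, let $\tau^*\ge1$ be the least power of two with $\lambda\tau^*\ge2\rho$. Lemma~\ref{lem:flat}(iii) gives $\widehat W(\tau^*)\le2$, so $\tau^*>1$. Bisection on the exponent finds $1<\tau\le\tau^*$ with $\widehat W(\tau)\le k+1<\widehat W(\tau/2)$. In all cases,
\begin{equation}\label{eq:scale}
W(\tau)\le k+2,\qquad\text{and if $\tau>1$, then}\quad W(\tau/2)\ge k\ \text{ and }\ \lambda\tau<4\rho.
\end{equation}

\item \emph{Round the light parts.} Write $\mu_u=\eta_u+\nu_u$, where $\eta_u$ and $\nu_u$ are the restrictions to the heavy and light $\tau$-blocks. Replace $\nu_u$ by the measure $\tilde\nu_u$ of Lemma~\ref{lem:round}.

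\item \emph{Reduce the heavy blocks.} If $\tau=1$, put $\tilde\eta_u:=\eta_u$. Otherwise, obtain $\tilde\eta_u$ by replacing the measure on each heavy block with the at most $k+1$ atoms given by Lemma~\ref{lem:moments}.
\end{enumerate}
The output is $\tilde\mu_u:=\tilde\eta_u+\tilde\nu_u$.

The two bounds on $W$ play opposite roles. The upper bound ensures that only $O(k)$ summands typically take values in their light parts, so few rounding errors occur. The lower bound ensures that some summand typically takes a value in its flat part at scale $\tau/2$. The sum is then insensitive to displacements of order $\tau$.

\begin{thm}\label{thm:compress}
Let $F$ and $\tilde F$ be the distribution functions of $\mu_1*\dots*\mu_N$ and $\tilde\mu_1*\dots*\tilde\mu_N$, and let $C(y):=e^{\lambda y}\prod_uL_{\mu_u}$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\#\tilde\mu_u=O\big(k(k+D(\mu_u))/\rho\big)$ for every $u$.
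\item $L_{\tilde\mu_u}(\theta)\le(1+9\cdot2^{-k})L_{\mu_u}(\theta)$ for every $u$ and $0\le\theta\le2\lambda$.
\item For every $y\in\mathbb R$,
\[
e^{-6k\rho}F(y)-40N2^{-k}C(y)\le\tilde F(y)\le e^{6k\rho}F(y)+40N2^{-k}C(y).
\]
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) follows from Lemmas~\ref{lem:round} and~\ref{lem:flat}(i), since $D(\nu_u)\le D(\mu_u)$.

For (ii), step (P2) moves mass to the right and so cannot increase $L(\theta)$. If $\tau>1$, then $\theta\tau<8\rho\le1/32$. On a heavy block $I=[b,b+\tau)$, apply Lemma~\ref{lem:moments} to $g(x)=e^{-\theta x}$ with $A=e^{-\theta b}$. The contribution of $I$ changes by at most
\[
8\cdot2^{-k}e^{-\theta b}\mu_u(I)\le9\cdot2^{-k}L_{\mu_u|_I}(\theta).
\]
Summing over the blocks proves (ii).

For (iii), put $\mu_u':=\eta_u+\tilde\nu_u$, and let $F'$ be the distribution function of $\mu_1'*\dots*\mu_N'$.

\textbf{Step 1:} We show that
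\begin{equation}\label{eq:step1}
F'(y)\le F(y)\le e^{3k\rho}F'(y)+2^{-k}C(y).
\end{equation}
The first inequality follows from \eqref{eq:compare}. For the second, expand the convolution of the measures $\eta_u+\nu_u$ according to the set $A$ of indices that contribute $\nu_u$. If $|A|\le3k$, then \eqref{eq:compare} bounds the term indexed by $A$ by $(1+\rho)^{3k}$ times the corresponding term of $F'(y)$.

Let $a_u:=L_{\nu_u}/L_{\mu_u}$. Since $\nu_u\le\phi_u^\tau$, we have $\sum_ua_u\le k+2$. By \eqref{eq:basic}, the remaining terms sum to at most
\[
C(y)\sum_{|A|>3k}\prod_{u\in A}a_u\prod_{u\notin A}(1-a_u)
\le2^{-3k}C(y)\prod_u(1+a_u)
\le2^{-3k}e^{k+2}C(y)\le2^{-k}C(y).
\]
The first inequality here multiplies each term by $2^{|A|-3k}\ge1$ and extends the sum to all $A$. This proves \eqref{eq:step1}.

If $\tau=1$, then $\tilde F=F'$ and (iii) follows. From now on assume $\tau>1$, and put $h:=(k+2)\tau$. By \eqref{eq:scale},
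\begin{equation}\label{eq:small}
e^{\lambda(h+\tau)}\le e^{4\rho(k+3)}\le2.
\end{equation}

\textbf{Step 2:} We show that
\begin{equation}\label{eq:step2}
F'(y-h)-32N2^{-k}C(y)\le\tilde F(y)\le F'(y+h)+32N2^{-k}C(y).
\end{equation}
Let $g$ be the function of Lemma~\ref{lem:step}, which decreases from $1$ at $y$ to $0$ at $y+h$. Replace $\mu_u'$ by $\tilde\mu_u$ one index at a time in the integral of $g$ against the convolution. When index $u$ is replaced, let $\omega$ be the convolution of the other factors. Part (ii) and $N\le2^k/16$ give $L_\omega\le2\prod_{v\ne u}L_{\mu_v}$.

Fix a heavy block $I=[b,b+\tau)$ of $\mu_u$. For each $z$, Lemma~\ref{lem:moments} shows that the integral of $g(z+\cdot)$ over $I$ changes by at most $8\cdot2^{-k}\mu_u(I)$. It does not change if $z+b>y+h$. Integrating against $\omega$, the change is at most
\[
8\cdot2^{-k}\mu_u(I)F_\omega(y+h-b)
\le8\cdot2^{-k}e^{\lambda(y+h+\tau)}L_{\mu_u|_I}L_\omega.
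\]
By \eqref{eq:small}, the sum over all heavy blocks and all indices is at most $32N2^{-k}C(y)$.

Since $\one_{(-\infty,y]}\le g\le\one_{(-\infty,y+h]}$, we obtain the upper bound in \eqref{eq:step2}. The same argument with $y-h$ in place of $y$ gives the lower bound, because $C(y-h)\le C(y)$.

\textbf{Step 3:} We show that
\begin{equation}\label{eq:step3}
F(y+h)\le e^{3k\rho}F(y)+3N2^{-k}C(y+h).
\end{equation}
Write $\phi_u:=\phi_u^{\tau/2}$. Expanding according to the first index that contributes its flat part gives
\[
\mu_1*\dots*\mu_N=(\mu_1-\phi_1)*\dots*(\mu_N-\phi_N)+\sum_{u=1}^N\phi_u*\omega_u,
\]
where $\omega_u$ is the convolution of the measures $\mu_v-\phi_v$ for $v<u$ and $\mu_v$ for $v>u$. By \eqref{eq:basic} and \eqref{eq:scale}, the first term contributes at most
\[
C(y+h)\prod_u\Big(1-\frac{L_{\phi_u}}{L_{\mu_u}}\Big)\le e^{-k}C(y+h)
\]
to $F(y+h)$.

For the other terms, use Lemma~\ref{lem:flat}(ii) at scale $\tau/2$ with $c=2k+4$, and integrate against $\omega_u$. With $x_0$ and $\sigma$ referring to $\mu_u$, this yields
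\[
F_{\phi_u*\omega_u}(y+h)\le(1+\rho)^{2k+5}\big(F_{\phi_u*\omega_u}(y)+\sigma F_{\omega_u}(y+h-x_0)\big).
\]
Moreover,
\[
\sigma F_{\omega_u}(y+h-x_0)\le\sigma e^{-\lambda x_0}e^{\lambda(y+h)}L_{\omega_u}\le2^{-k}C(y+h).
\]
Summing over $u$ and using $(1+\rho)^{2k+5}\le e^{3k\rho}\le2$ proves \eqref{eq:step3}.

\textbf{Step 4:} We combine the estimates. By \eqref{eq:step1}--\eqref{eq:step3},
\[
\tilde F(y)\le F(y+h)+32N2^{-k}C(y)\le e^{3k\rho}F(y)+38N2^{-k}C(y).
\]
Applying \eqref{eq:step3} and \eqref{eq:step1} at $y-h$ gives
\[
F'(y-h)\ge e^{-6k\rho}F(y)-(3N+1)2^{-k}C(y).
\]
Together with \eqref{eq:step2}, this proves the lower bound in (iii).
\end{proof}

\section{Dynamic Programming in Near-Linear Time}\label{sec:dp}

We return to the instance of Section~\ref{sec:prelim}. After shifting the variables and the threshold, assume $\min X_i=0$ for all $i$. If $T<0$, then $G=0$. If $T=0$, then $G=\prod_i\mbP[X_i=0]$. We therefore assume $T\ge1$. Adding variables equal to zero, we also assume that $n$ is a power of two.

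Let $\mu_i$ be the law of $X_i$ restricted to $[0,T]$. Then $|\mu_i|\le1$, $\mu_i(0)\ge p$, and $G=F_{\mu_1*\dots*\mu_n}(T)$.

\subsection{Choice of the Tilt}

The additive error in Theorem~\ref{thm:compress} is a small multiple of the Chernoff bound
\[
\Gamma(\theta):=e^{\theta T}\prod_{i=1}^nL_{\mu_i}(\theta).
\]
The next lemma turns it into a relative error.

\begin{lemma}\label{lem:tilt}
Let $J:=\lceil n\ln(1/p)\rceil+1$. With $\tO(s)$ operations, one can find $\lambda\in\{1/T,2/T,\dots,J/T\}$ such that $\Gamma(\lambda)\le(30n/p)\,G$.
\end{lemma}
\begin{proof}
Under $\mbP_\theta$, let $Y_1,\dots,Y_n$ be independent with
\[
\mbP_\theta[Y_i=x]=\mu_i(x)e^{-\theta x}/L_{\mu_i}(\theta),
\]
and let $S$ be their sum. Then
\begin{equation}\label{eq:tilt}
\frac{G}{\Gamma(\theta)}=\mbE_\theta\big[e^{-\theta(T-S)}\one\{S\le T\}\big],
\qquad
\mbP_\theta[Y_i>y]\le\frac{e^{-\theta y}}p\quad(y\ge0).
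\end{equation}

We first show that $\inf_\theta\Gamma(\theta)\le(4n/p)G$. If $\mbP_0[S\le T]\ge1/2$, then $\Gamma(0)\le2G$. Otherwise, $\mbP_\theta[S\le T]$ is continuous and tends to $1$ as $\theta\to\infty$, so it equals $1/2$ for some $\theta$.

At this $\theta$, take an independent copy $(Y_i')$ and put
\[
S_i:=Y_1'+\dots+Y_i'+Y_{i+1}+\dots+Y_n.
\]
With probability $1/4$, we have $S_0\le T<S_n$. On that event, some $i$ satisfies $S_{i-1}\le T<S_i\le S_{i-1}+Y_i'$. The variable $S_{i-1}$ has the law of $S$ and is independent of $Y_i'$. A union bound and \eqref{eq:tilt} give
\[
\frac14\le\sum_{i=1}^n\mbP_\theta[S_{i-1}\le T,\ Y_i'>T-S_{i-1}]\le\frac np\cdot\frac G{\Gamma(\theta)}.
\]

It remains to minimize $\psi:=\ln\Gamma$ approximately. This function is convex and satisfies
\[
\psi'\le T,\qquad\psi(0)\le0,\qquad\psi(\theta)\ge\theta T-n\ln(1/p).
\]
It therefore has a minimizer in $[0,n\ln(1/p)/T]$, and the minimum over the stated grid is at most $\min\psi+1$.

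Estimate the differences $\psi((j+1)/T)-\psi(j/T)$ to within $1/J$, at a cost of $\tO(s)$ each. Bisection finds a grid point at which the estimated left difference is negative and the estimated right difference is nonnegative, omitting the missing condition at an endpoint. By convexity, its value exceeds the grid minimum by at most $1$. Finally, $4e^2<30$.
\end{proof}

\subsection{Dynamic Programming Formulation}

Fix $\lambda$ as in Lemma~\ref{lem:tilt}, and put
\[
H:=\log_2n+1,\qquad k:=\Big\lceil c_0\ln\frac s{p\epsilon}\Big\rceil,\qquad\rho:=\frac{\epsilon}{16kH},
\]
where $c_0$ is a sufficiently large absolute constant. In particular,
\[
k\ge\max\{16,H,\ln(1/p)\},\qquad2^k\ge32n,\qquad2^{-k}\le\rho/100.
\]

Place the variables at the leaves of a complete binary tree, and identify each node $v$ with its set of leaves. Define $Z_v:=\prod_{i\in v}L_{\mu_i}(\lambda)$. If $\mu$ is a measure stored at $v$, the \emph{tilted weight} of its atom $x$ is $\mu(x)e^{-\lambda x}/Z_v$.

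The algorithm processes the $H$ levels of the tree from the leaves to the root. Each level has three steps.
\begin{enumerate}[label=(R\arabic*)]
\item \emph{Combine.} At leaf $i$, take $\mu_i$. At an internal node, convolve the measures of its children. This parallels the nested recursion in \eqref{eq:nested}, applied to the stored measures.
\item \emph{Trim.} Delete atoms so that every remaining atom has tilted weight at least $2^{-k}$ and every deleted atom has tilted weight below $2^{1-k}$.
\item \emph{Compress.} Apply (P1)--(P3) to the family of all measures on the level.
\end{enumerate}
The output $\widehat G$ is the distribution function of the root measure at $T$. If a measure becomes zero, the algorithm outputs zero; the error bound below excludes this case.

Atom positions are stored exactly. Weights are stored in floating point with $O(k)$-bit mantissas. After (R1), after (R3), and in the final sum, they are rounded down with relative error at most $2^{-k}$.

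Step (P3) uses exact arithmetic. Apart from that step, we only add, multiply and divide positive numbers, and evaluate exponentials at arguments of size $2^{O(k)}$. Each required sum can thus be computed with relative error $2^{-k}$ at a cost of $\tO(1)$ per term. This suffices to choose $r_I$, $\beta_j$ and $\widehat W$, and to trim, within the stated tolerances.

\subsection{Approximation Result}

We first bound the sizes of the stored measures.

\begin{lemma}\label{lem:size}
At every stage of the algorithm, the product of $L_\mu(\lambda)$ over the measures on the current level is at most $2\prod_iL_{\mu_i}(\lambda)$. At a node with $m$ leaves, the tilted weights sum to at most $2$, the trimmed measure has depth at most $5k^{3/2}\sqrt m$, and the compressed measure has $O(k^{9/2}\sqrt m/\epsilon)$ atoms.
\end{lemma}
\begin{proof}
Let $\mu_i^\circ\le\mu_i$ be the trimmed measure at leaf $i$. Trimming and rounding down cannot increase $L(\theta)$. There are fewer than $2n$ nodes, and $(1+9\cdot2^{-k})^{2n}\le2$. Hence, after the first trimming, Theorem~\ref{thm:compress}(ii) gives
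\begin{equation}\label{eq:laplace}
\prod_{v\in V}L_{\mu^{(v)}}(\theta)\le2\prod_{v\in V}\prod_{i\in v}L_{\mu_i^\circ}(\theta),
\qquad0\le\theta\le2\lambda,
\end{equation}
for any set $V$ of nodes on the current level, with stored measures $\mu^{(v)}$. Taking $\theta=\lambda$ proves the assertions about the product and the tilted weights. These assertions are immediate before the first trimming.

An atom $x$ of $\mu_i$ has tilted weight at most $e^{-\lambda x}/p$. Thus every atom of $\mu_i^\circ$ satisfies $0\le\lambda x\le2k$. Hoeffding's lemma \cite{Hoeffding} states that a random variable $Y$ with values in an interval of length $\ell$ satisfies $\mbE e^{tY}\le\exp(t\mbE Y+t^2\ell^2/8)$. The tilted weights of $\mu_i^\circ$ sum to at most $1$, so there is a number $c_i$ with
\[
L_{\mu_i^\circ}((1-t)\lambda)\le L_{\mu_i}(\lambda)\exp(tc_i+t^2k^2/2),\qquad|t|\le1.
\]

Let $v$ have $m$ leaves, and put $c_v:=\sum_{i\in v}c_i$. By \eqref{eq:laplace}, every atom $x$ that survives trimming at $v$ satisfies
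\[
2^{-k}e^{t\lambda x}\le2\exp(tc_v+mt^2k^2/2),\qquad|t|\le1.
\]
Taking $t=\pm(mk)^{-1/2}$ gives $|\lambda x-c_v|\le d$, where $d:=2k^{3/2}\sqrt m$. The trimmed measure therefore has total mass at most $2Z_ve^{c_v+d}$, and each atom has weight at least $2^{-k}Z_ve^{c_v-d}$. Its depth is at most $2d+(k+1)\ln2\le5k^{3/2}\sqrt m$.

The bound on the number of atoms follows from Theorem~\ref{thm:compress}(i) and $1/\rho\le16k^2/\epsilon$.
\end{proof}

\begin{thm}\label{thm:main}
The algorithm is deterministic and returns an $\epsilon$-approximation of $\mbP[X_1+\dots+X_n\le T]$ using $\tO(s+n\epsilon^{-2})$ operations.
\end{thm}
\begin{proof}
\textbf{Step 1:} We bound the running time. By Lemma~\ref{lem:size}, convolution at an internal node with $m$ leaves generates $O(k^9m\epsilon^{-2})$ pairs of atoms. The values of $m$ sum to $n$ on each level. The total number of atoms and pairs generated in (R1) is therefore
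\[
M=O(s+k^{10}n\epsilon^{-2}).
\]
Sorting, merging and trimming cost $\tO(1)$ per atom or pair.

Since $\lambda\ge1/T$, we have $\tau^*\le T$. Thus (P1) examines $O(\log(B+\log n+2))$ scales, with one scan of the nonempty blocks for each. Step (P2) takes one further scan.

In (P3), the tilted weights in a block are at least $2^{-k}$ and sum to at most $2$, and $\lambda\tau<1$. After scaling by a common power of two, the weights are therefore integers with sum $2^{O(k)}$. Lemma~\ref{lem:moments} gives a cost of $\tO(1)$ per atom. Including Lemma~\ref{lem:tilt}, the total cost is $\tO(M)$.

\textbf{Step 2:} We bound the error. At each stage, consider the distribution function at $T$ of the convolution of all measures on the current level. Its initial value is $G$, and exact convolution in (R1) leaves it unchanged. The other operations affect it as follows.

All floating-point roundings together contribute a factor between $(1-2^{-k})^{4n}$ and $1$. The lower endpoint is at least $e^{-\epsilon/8}$ when $c_0$ is large.

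Deleting an atom in (R2) decreases the value by at most $2^{1-k}\cdot2\Gamma(\lambda)$, by \eqref{eq:basic} and \eqref{eq:laplace}. At the leaves, the same bound follows from \eqref{eq:basic} alone. At most $M$ atoms are deleted.

On a level with $N$ nodes, Theorem~\ref{thm:compress}(iii) and Lemma~\ref{lem:size} show that (R3) contributes a factor $e^{\pm6k\rho}$ and an additive error of at most $80N2^{-k}\Gamma(\lambda)$. Over all levels, $6k\rho H=3\epsilon/8$.

By Lemma~\ref{lem:tilt}, the sum of all additive errors is
\[
E=O\big((M+n)2^{-k}\big)\Gamma(\lambda)
=O\Big(\frac{k^{10}s^2}{p\epsilon^2}\,2^{-k}\Big)G.
\]
This is at most $\epsilon G/8$ when $c_0$ is large. Consequently,
\[
e^{-\epsilon}G\le e^{-\epsilon/2}G-E\le\widehat G\le e^{\epsilon/2}(G+E)\le e^{\epsilon}G.\qedhere
\]
\end{proof}

The theorem also locates quantiles, including those at exponentially small risk levels.

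\begin{cor}
Let $S=X_1+\dots+X_n$, and let $\alpha\in(0,1)$ be a rational number of bit length at most $B$. With $\tO(B(s+n\epsilon^{-2}))$ operations, one can deterministically find an integer $z$ such that
\[
\VaR_{e^{-\epsilon}\alpha}[S]\le z\le\VaR_{e^{\epsilon}\alpha}[S].
\]
\end{cor}
\begin{proof}
Let $\widehat G(z)$ be the estimate of $\mbP[S\le z]$, using the exact values $0$ and $1$ at $\min S-1$ and $\max S$. With $O(B+\log n)$ estimates, bisection finds $z$ such that $\widehat G(z-1)\le\alpha<\widehat G(z)$. Then $\mbP[S\le z-1]\le e^\epsilon\alpha$ and $\mbP[S\le z]>e^{-\epsilon}\alpha$.
\end{proof}

\section{Application: Counting Knapsack Solutions}\label{sec:app}

\subsection{The 0--1 Problem}

\begin{cor}\label{cor:01}
Given positive integers $w_1,\dots,w_n$ and $T$, an $\epsilon$-approximation of
\[
\#\Big\{x\in\{0,1\}^n:\sum_iw_ix_i\le T\Big\}
\]
can be computed deterministically with $\tO(n\epsilon^{-2})$ operations.
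\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} with $X_i$ uniform on $\{0,w_i\}$, so that $s=2n$ and $p=1/2$. Multiply the result by $2^n$.
\end{proof}

The dependence on $n$ is optimal up to logarithmic factors. If all weights exceed $T$, the count is $1$, and changing any one weight to $T$ makes it $2$. A deterministic algorithm with $\epsilon\le1/4$ must therefore read every weight.

\subsection{Integer Multiplicities}

Now item $i$ may be used up to $u_i\le U$ times, where the bounds are given in binary. The best previous bound we know of is $\tO(n^{5/2}\epsilon^{-3/2})$ \cite{GMW}. In this subsection, $\tO$ also hides powers of $\log U$.

\begin{cor}\label{cor:int}
An $\epsilon$-approximation of the number of integer vectors $x$ with $0\le x_i\le u_i$ and $\sum_iw_ix_i\le T$ can be computed deterministically with $\tO(n\epsilon^{-2})$ operations.
\end{cor}
\begin{proof}
Let $X_i$ be uniform on $\{0,w_i,\dots,u_iw_i\}$. Then $p\ge1/(U+1)$ and $s\le n(U+1)$, so $k=O(\log(nU/\epsilon))$. We run the algorithm with accuracy $\epsilon/2$ and multiply its output by $\prod_i(u_i+1)$ in floating point. The error analysis is unchanged. It remains to choose $\lambda$ and process the leaves without listing their atoms.

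Restriction to $[0,T]$ and trimming each retain an initial segment of an arithmetic progression, which can be found by bisection. The Laplace transform of a progression is a geometric sum. It can be evaluated by doubling, with $O(\log U)$ operations on positive numbers. This implements Lemma~\ref{lem:tilt} and (R2).

For the scan at scale $\tau$, let $a$ be the common atom weight and put $q:=\lceil\tau/w_i\rceil$. Every block has at most $q$ atoms. Every nonempty block other than the first and last has at least $q/2$. Once $\rho\alpha_I\ge2qa$, all remaining blocks are light and form a single progression. The scan can certify this condition by the time $\rho\alpha_I\ge4qa$.

Before that time, each nonempty block other than the first and last raises the level by at least
\[
\min\{qa/2,\rho\alpha_I/2\}\ge\rho\alpha_I/8.
\]
The depth is at most $\ln(U+1)=O(k)$, so only $O(k/\rho)$ blocks are scanned. The light part is a union of $O(k/\rho)$ progressions with equal atom weights. Lemma~\ref{lem:round} can be applied to it by counting atoms.

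Each heavy block contains a progression. Let $P_t$ be the counting measure on $\{0,\dots,t-1\}$, and let $\delta_t$ be the unit mass at $t$. Then
\[
P_{2t}=P_t+\delta_t*P_t,\qquad P_{t+1}=P_t+\delta_t.
\]
Equality of moments through order $k$ is preserved by addition and by affine changes of variable. We can therefore apply the elimination in Lemma~\ref{lem:moments}, using exact integer indices, after each of $O(\log U)$ such steps. Each elimination involves at most $2k+2$ atoms. The resulting weights solve a Vandermonde system whose right side consists of integer power sums, so they have $k^{O(1)}$ bits. This gives at most $k+1$ atoms with exactly the required moments, at cost $\tO(1)$ per block.

Each leaf thus costs $\tO(1/\epsilon)$ operations, and the higher levels are processed as before.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that \#Knapsack admits a deterministic approximation scheme that is near-linear in the number of items. The scheme resembles the nested VaR recursion and uses a common scale on each level to keep rounding errors from accumulating.

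Several questions remain. The factor $\epsilon^{-2}$ comes from convolving two lists pair by pair, and it may be possible to reduce it. We have not optimized the logarithmic factors, which are large. It would also be useful to extend the compression theorem to several simultaneous knapsack constraints, or to recursions that choose an action at each stage, as in VaR Markov decision processes.

\appendix
\section{Auxiliary Lemmas}

\begin{lemma}\label{lem:moments}
Let $k\ge16$, and let $\mu$ be a measure on $I=[b,b+\tau)$. There is a measure $\tilde\mu$, supported on at most $k+1$ atoms of $\mu$, such that
\[
\Big|\int g\,d\tilde\mu-\int g\,d\mu\Big|\le8A\,2^{-k}|\mu|
\]
whenever $g\in C^{k+1}$ and $|g^{(j)}|\le A(2/\tau)^j$ on $I$ for $1\le j\le k+1$. If the weights of $\mu$ are integers with sum $2^{O(k)}$, then $\tilde\mu$ can be computed with $k^{O(1)}$ operations per atom.
\end{lemma}
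\begin{proof}
Put $y(x):=(x-b)/\tau\in[0,1)$, and let $\hat y(x)$ be its truncation to $2k$ binary digits. Merge atoms with the same $\hat y$ into one of them. Then insert the atoms into a working list, one at a time.

When the list has $k+2$ atoms, their vectors $(1,\hat y,\dots,\hat y^k)$ are linearly dependent. The coefficients of a nontrivial dependence have both signs, since they sum to zero. Subtract from the weights the largest multiple of these coefficients that keeps all weights nonnegative, and remove the atoms whose weights vanish. This preserves the moments of $\hat y$ of orders $0,\dots,k$.

After each elimination, the weights are the unique solution of a Vandermonde system. Its right side consists of the moments of the atoms inserted so far. By Cramer's rule, the weights have $k^{O(1)}$ bits, which proves the cost bound.

The final measure satisfies $|\tilde\mu|=|\mu|$. For $1\le j\le k$, we have $|y^j-\hat y^j|\le k2^{-2k}$. The $j$th moments of $y$ under the two measures therefore differ by at most $2k2^{-2k}|\mu|\le2^{-k}|\mu|$. Taylor's formula at $b$ bounds the difference of the integrals by
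\[
A|\mu|\Big(2^{-k}\sum_{j=1}^k\frac{2^j}{j!}+\frac{2\cdot2^{k+1}}{(k+1)!}\Big)
\le e^2A\,2^{-k}|\mu|.
\]
Here we used $2^{k+1}/(k+1)!\le(2e/(k+1))^{k+1}\le2^{-k-1}$. Finally, $e^2<8$.
\end{proof}

\begin{lemma}\label{lem:step}
For every $y\in\mathbb R$, $\tau>0$ and integer $k\ge1$, there is a non-increasing $g\in C^{k+1}(\mathbb R)$ such that $g=1$ on $(-\infty,y]$, $g=0$ on $[y+(k+2)\tau,\infty)$, and $|g^{(j)}|\le(2/\tau)^j$ for $1\le j\le k+1$.
\end{lemma}
\begin{proof}
Let $(Kf)(x):=\tau^{-1}\int_0^\tau f(x-t)\,dt$, and take $g:=K^{k+2}\one_{(-\infty,y]}$. Monotonicity and the stated values follow from the definition. The first application of $K$ gives a continuous function. For continuous $f$,
\[
(Kf)'=\frac{f-f(\cdot-\tau)}{\tau}.
\]
This difference operator commutes with $K$ and has supremum norm at most $2/\tau$, while $K$ does not increase the supremum norm. Applying it $j$ times proves the derivative bound.
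\end{proof}

\end{document}
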